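\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PPM}{\textsc{PPM}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lcp}{\operatorname{lcp}}
\newcommand{\colm}{\mathsf{col}}
\newcommand{\rowm}{\mathsf{row}}
\newcommand{\opn}{\mathsf{open}}
\newcommand{\cls}{\mathsf{close}}
\newcommand{\pair}{\mathsf{pair}}
\newcommand{\cI}{\mathcal{I}}

\title{How Fast Can Small Patterns Be Found?\\
A $2^{k^{3/2-o(1)}}$ Lower Bound for Permutation Pattern Matching}
\author{Claude}
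\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Permutation Pattern Matching} asks whether a permutation of length $k$ occurs in a permutation of length $n$. Guillemot and Marx (SODA 2014) showed that it is fixed-parameter tractable, and with a bound of Fox their algorithm runs in time $2^{O(k^2)}n$. It has remained open whether the dependence on $k$ can be lowered to $2^{O(k\log k)}$, or even to $2^{O(k)}$. We show that it cannot: under the Exponential Time Hypothesis, there is no algorithm with running time $2^{o(k^{3/2}/\log k)}n^{O(1)}$. The same reduction excludes running time $n^{o(k/\log k)}$. It also shows that the Guillemot--Marx algorithm is optimal, up to a factor $\log k$ in the exponent, on texts whose largest grid has order $O(\sqrt k)$.

Our starting point is the analysis of constraint satisfaction problems (CSPs) with few variables and a large ordered domain by Jonsson, Lagerkvist, de Vlas and Wahlstr\"om. There, relations without large grids give tractability through twin-width, while hardness comes from monotone projections combined with the flip permutation. We prove that a small part of the flip is enough for hardness. Every bounded-degree binary CSP over a domain of size $N$ can be transformed in polynomial time into an equivalent one whose relations contain only grids of order $O(\log N)$. Such an instance with $p$ variables can then be encoded by a pattern of length $O(p+\log^2N)$.
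\end{abstract}

\section{Introduction}

This paper concerns the parameterized complexity of \textsc{Permutation Pattern Matching} (\PPM). The input is a \emph{pattern} $\pi$ of length $k$ and a \emph{text} $\tau$ of length $n$, both permutations, and the question is whether $\tau$ has a subsequence that is ordered like $\pi$. The problem is fixed-parameter tractable (FPT) in $k$, and we ask how the running time must grow with $k$. Section~\ref{sec:background} reviews earlier work, Section~\ref{sec:summary} states our results, and Section~\ref{sec:applications} lists further consequences.

\subsection{Background}\label{sec:background}

Bose, Buss and Lubiw~\cite{BBL} proved that \PPM{} is NP-complete. The exponent in the brute-force running time $n^{k+O(1)}$ was lowered to about $2k/3$ by Albert et al.~\cite{AAAH}, to $0.47k+o(k)$ by Ahal and Rabinovich~\cite{AR}, and to $k/4+o(k)$ by Berendsohn, Kozma and Marx~\cite{BKM}.

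Guillemot and Marx~\cite{GM} removed $k$ from the exponent of $n$ by a win/win argument. If the text contains a $k\times k$ grid, then it contains every pattern of length $k$. Otherwise, the Marcus--Tardos theorem~\cite{MT} gives a decomposition of the text whose width $d$ depends only on $k$, and dynamic programming solves the instance in time $(dk)^{O(k)}n$. Fox~\cite{Fox} showed that one can take $d=2^{O(k)}$, which gives running time $2^{O(k^2)}n$. These decompositions are the origin of \emph{twin-width}~\cite{TW1,TW4}.

The right dependence on $k$ has been open since then. Fox also proved that the Marcus--Tardos constants are superpolynomial, but this limits only one method. It does not exclude a different algorithm with running time $2^{O(k\log k)}n^{O(1)}$, or even $2^{O(k)}n^{O(1)}$. It is known that \PPM{} is unlikely to have a polynomial kernel~\cite{BCKM}. The variant in which every pattern element has its own list of admissible text elements is W[1]-hard~\cite{GM}. Under the Exponential Time Hypothesis (ETH), neither this variant nor the counting problem can be solved in time $f(k)n^{o(k/\log k)}$~\cite{BKM}. For \PPM{} itself, we know of no earlier lower bound that grows faster than $2^{O(k)}$.

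The obstacle is the win/win argument itself. A reduction that writes arbitrary constraints into the text creates large grids, and a text with a large grid is a yes-instance whatever the constraints say.

A useful description of this obstacle comes from Jonsson, Lagerkvist, de Vlas and Wahlstr\"om~\cite{JLVW}. They study CSPs with few variables over a large ordered domain, where constraints access the variables through monotone maps. They split the standard W[1]-hardness reduction into two kinds of constraints on lexicographically ordered pairs. \emph{Projection} constraints compare first components, and they are monotone and harmless. \emph{Flip} constraints relate $(a,b)$ to $(b,a)$, and they are responsible for all large grids. For binary languages, they show that a language that cannot express the flip defines only relations of constant grid-rank, so that the CSP is FPT by twin-width. A related use of twin-width appears in the work of Hatzel et al.~\cite{Hatzel} on directed multicuts.

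Pattern matching is not treated in~\cite{JLVW}, but it is a problem of this kind: it has $k$ variables that range over the text, and its constraints are comparisons in two linear orders. We therefore ask a quantitative question. How large must the grids in a flip constraint be if the CSP is to remain as hard as an arbitrary one?

\subsection{Summary of Results}\label{sec:summary}

Our main result answers the question about $2^{O(k\log k)}$ in the negative. A relation or permutation is \emph{$t$-grid-free} if its matrix cannot be cut by $t-1$ horizontal and $t-1$ vertical lines into $t^2$ non-empty zones (Definition~\ref{def:grid}).

\begin{theorem}\label{thm:main}
Assuming ETH, there is a constant $c>0$ such that \PPM{} cannot be solved in time $2^{ck^{3/2}/\log k}\cdot n^{O(1)}$. This holds even for instances where $n\le 2^{O(\sqrt k)}$ and the text is $O(\sqrt k)$-grid-free.
\end{theorem}

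We do not match the upper bound $2^{O(k^2)}n$; the remaining gap is discussed in Section~\ref{sec:discussion}. The proof has two new components, which we describe next.

\subsubsection{Removing Large Grids}

We first show that grids of logarithmic order suffice to simulate arbitrary constraints.

\begin{theorem}\label{thm:thin}
Let $\cI$ be a binary CSP instance of maximum degree at most $4$, with $p$ variables and domain size at most $2^r$, where $r\ge1$. In time polynomial in $p$ and $2^r$, one can compute an equivalent instance with the same constraint graph, whose domain is ordered and has size at most $2^{6r}$, and whose relations are all $2048r$-grid-free.
\end{theorem}

Large grids are destroyed by deleting random dyadic rectangles from each relation. This device is due to Fox~\cite{Fox}, who used it to construct dense pattern-avoiding matrices. On its own it would also delete the solutions of the CSP. We therefore interleave the bits of each value with free bits, and prove that the free bits can always be set so that a given solution avoids every deleted rectangle.

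\subsubsection{From Constraints to Patterns}

We then encode the resulting instance by two permutations. The basic layout follows the reduction of Berendsohn, Kozma and Marx~\cite{BKM} for the variant with lists. Our task is to enforce the lists without having them. Inflating selected points in order to pin down an occurrence is a known technique; see Jel\'inek and Kyn\v{c}l~\cite{JK}. We inflate a single point into a grid that is too large to occur elsewhere in the text. By Theorem~\ref{thm:thin} a small grid suffices, and its size is added to the length of the pattern only once.

\begin{theorem}\label{thm:reduction}
Let $\cI$ be a binary CSP instance of maximum degree at most $4$, with $p$ variables and domain size at most $2^r$, where $r\ge1$. In time polynomial in $p$ and $2^r$, one can compute permutations $\pi$ and $\tau$ such that $\pi$ occurs in $\tau$ if and only if $\cI$ is satisfiable. Moreover, $|\pi|=\Theta(p+r^2)$, $|\tau|\le p\cdot2^{O(r)}$, and $\tau$ is $O(\sqrt p+r)$-grid-free.
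\end{theorem}

With $p=\Theta(r^2)$, a pattern of length $k$ thus represents $\Theta(k)$ variables of $\Theta(\sqrt k)$ bits each. This is the source of the exponent $3/2$. The factor $\log k$ is the usual loss in lower bounds for sparse CSPs~\cite{Marx}.

\subsection{Applications}\label{sec:applications}

Three further statements follow, and they are proved in Section~\ref{sec:consequences}. Figure~\ref{fig:summary} compares our bounds with the known algorithms.

\paragraph{The exponent of $n$.}
Since \PPM{} is FPT, no lower bound of the form $f(k)n^{g(k)}$ with arbitrary $f$ and unbounded $g$ can hold. Without the factor $f(k)$, however, the algorithms of~\cite{AAAH,AR,BKM} are close to optimal: under ETH, \PPM{} has no $n^{o(k/\log k)}$-time algorithm.

\paragraph{Texts without large grids.}
On $t$-grid-free texts, the Guillemot--Marx algorithm with Fox's bound takes time $2^{O(k(t+\log k))}n$. The product $kt$ arises because a width that is exponential in $t$ is raised to the power $k$. Under ETH, no algorithm can replace this product by $o(kt/\log k)$.

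\paragraph{CSPs with few variables.}
The tractable binary languages of~\cite{JLVW} define relations whose grid-rank is bounded by a constant. We show that binary CSPs are already W[1]-hard, parameterized by the number of variables, when all relations are $O(\log N)$-grid-free, where $N$ is the domain size.

\begin{figure}[tbp]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Measure} & \textbf{Known algorithm} & \textbf{Excluded under ETH}\\
\midrule
Pattern length $k$ & $2^{O(k^2)}n$ \cite{GM,Fox} & $2^{o(k^{3/2}/\log k)}n^{O(1)}$ (Theorem~\ref{thm:main})\\
\midrule
Exponent of $n$ & $n^{k/4+o(k)}$ \cite{BKM} & $n^{o(k/\log k)}$ (Corollary~\ref{cor:ppm})\\
\midrule
$t$-grid-free texts & $2^{O(k(t+\log k))}n$ \cite{GM,Fox} & $2^{o(kt/\log k)}n^{O(1)}$ (Corollary~\ref{cor:ppm})\\
\bottomrule
\end{tabular}
\caption{Upper and lower bounds for \PPM.}
\label{fig:summary}
\end{figure}

\paragraph{Roadmap.}
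Section~\ref{sec:prelims} fixes terminology and states the two published results that our proofs use. Theorem~\ref{thm:thin} is proved in Section~\ref{sec:thin}, Theorem~\ref{thm:reduction} in Section~\ref{sec:encode}, and Theorem~\ref{thm:main} in Section~\ref{sec:lower}. Open questions are collected in Section~\ref{sec:discussion}.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm. Tuples of integers, and binary strings of equal length, are ordered lexicographically. For subsets $I,I'$ of a linear order, $I<I'$ means that every element of $I$ precedes every element of $I'$.

\subsection{Parameterized Complexity and ETH}

We refer to~\cite{book} for the classes FPT and W[1]. ETH states that, for some $\varepsilon>0$, \textsc{3-SAT} with $n$ variables cannot be solved in time $O(2^{\varepsilon n})$. We use it through the following standard consequence of the sparsification lemma.

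\begin{theorem}[\cite{IPZ}; see also~\cite{CFG}]\label{thm:col}
Assuming ETH, there is a $\delta>0$ such that \textsc{3-Colouring} on graphs with $\nu$ vertices and maximum degree at most $4$ cannot be solved in time $O(2^{\delta\nu})$.
\end{theorem}

We also need the routing property of Bene\v{s} networks.

\begin{theorem}[\cite{Benes}; see~\cite{Leighton}]\label{thm:benes}
For every $d\ge1$ there is a graph $B_d$ on $\{0,\dots,2d\}\times\{0,1\}^d$ with the following properties. Edges join consecutive layers only, and every vertex has two neighbours in each adjacent layer. For every permutation $\sigma$ of $\{0,1\}^d$, there are vertex-disjoint paths from $(0,x)$ to $(2d,\sigma(x))$, one for each $x\in\{0,1\}^d$. The graph and the paths can be computed in time polynomial in $2^d$.
\end{theorem}

\subsection{Constraint Satisfaction Problems}

A \emph{binary CSP instance} $\cI$ consists of variables $1,\dots,p$, a domain $[N]$, a set $F$ of pairs $(u,v)$ with $1\le u<v\le p$, and a relation $R_{uv}\subseteq[N]^2$ for every $(u,v)\in F$. A \emph{solution} is a map $\alpha\colon[p]\to[N]$ with $(\alpha(u),\alpha(v))\in R_{uv}$ for all $(u,v)\in F$. Two instances are \emph{equivalent} if both or neither have a solution. The \emph{constraint graph} is the undirected graph $([p],F)$, and the \emph{maximum degree} of $\cI$ is that of this graph. Any finite linear order may serve as the domain, by identifying it with $[N]$.

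\subsection{Permutations and Grids}

We view a permutation as a finite set of points in the plane with distinct $x$-coordinates and distinct $y$-coordinates. Only the two induced linear orders matter. An \emph{occurrence} of $\pi$ in $\tau$ is a map $f\colon\pi\to\tau$ that strictly preserves both orders. Two points form a \emph{decreasing pair} if the left one is the higher one.

\begin{quote}
\textsc{Permutation Pattern Matching} (\PPM)\\
\textbf{Instance:} Permutations $\pi$ and $\tau$ with $|\pi|=k$ and $|\tau|=n$.\\
\textbf{Parameter:} $k$.\\
\textbf{Question:} Is there an occurrence of $\pi$ in $\tau$?
\end{quote}

A \emph{block} of a permutation is a set of points that is consecutive in both orders. A permutation is \emph{simple} if its only block with more than one point is the whole permutation. To \emph{inflate} a point $z$ by a permutation $\gamma$ is to replace $z$ by a block that is a copy of $\gamma$ and that compares to all other points as $z$ did.

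\begin{definition}\label{def:grid}
Let $X$ and $Y$ be linear orders and let $S\subseteq X\times Y$ be finite. A \emph{$t$-grid} in $S$ consists of intervals $I_1<\dots<I_t$ of $X$ and $J_1<\dots<J_t$ of $Y$ such that $S\cap(I_i\times J_j)\neq\emptyset$ for all $i,j\in[t]$. If there is no $t$-grid, then $S$ is \emph{$t$-grid-free}.
\end{definition}

The definition covers both relations and permutations. A subset of a $t$-grid-free set is $t$-grid-free. If $\pi$ has a $t$-grid and occurs in $\tau$, then $\tau$ has a $t$-grid.

\section{Relations without Large Grids}\label{sec:thin}

In this section we prove Theorem~\ref{thm:thin}. We construct one relation $M$ that has no large grid, but in which any value can be represented so that it is compatible with any four given elements. Intersecting every constraint with $M$ then gives the theorem.

\subsection{A Grid-free Relation with an Extension Property}

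Fix $r\ge1$, and let
\[
\lambda=\lceil\log r\rceil+4,\qquad \ell=\lambda+2r,\qquad t=2048r,\qquad q=\frac1{256r}.
\]
Then $16r\le2^\lambda<32r$ and $\ell\le3r+3\le6r$. We write a string $y\in\{0,1\}^\ell$ as
\[
y=w\,b_1a_1\,b_2a_2\cdots b_ra_r,\qquad w\in\{0,1\}^\lambda,\quad a_j,b_j\in\{0,1\},
\]
and define its \emph{value} to be $\val(y)=a_1\cdots a_r$. The remaining bits are \emph{free}.

\begin{lemma}\label{lem:M}
In time $2^{O(r)}$ one can compute a relation $M\subseteq\{0,1\}^\ell\times\{0,1\}^\ell$ with the following properties.
\begin{enumerate}
\item[(M1)] $M$ is $t$-grid-free.
\item[(M2)] For all $x_1,\dots,x_4\in\{0,1\}^\ell$ and all $a\in\{0,1\}^r$, there is a string $y\in\{0,1\}^\ell$ with $\val(y)=a$ and $(x_i,y)\in M$ for every $i\in[4]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{node} is a binary string of length at most $\ell$, and every string counts as a prefix of itself. \emph{Mark} each pair of nodes $(\xi,\eta)$ with $|\eta|>\lambda$ independently with probability $q$. Pairs with $|\eta|\le\lambda$ are never marked. Let $M$ consist of all $(x,y)$ such that no pair $(\xi,\eta)$ with $\xi$ a prefix of $x$ and $\eta$ a prefix of $y$ is marked. We define two families of bad events, and then find a marking that avoids all of them.

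\medskip\noindent\emph{Events for (M1).}
A \emph{tree} is a prefix-closed set of nodes. For trees $U$ and $V$ with exactly $t$ nodes each, let $A(U,V)$ be the event that no pair in $U\times V$ is marked. We claim that (M1) holds if none of these events occurs.

For a non-empty interval $I$ of $\{0,1\}^\ell$, let $\lcp(I)$ be the longest common prefix of its elements. If $|I|=1$, then $\lcp(I)$ is the element of $I$. Otherwise, $I$ contains a string that starts with $\lcp(I)0$ and one that starts with $\lcp(I)1$, so it contains the string $\lcp(I)10\cdots0$. In both cases, the node $\lcp(I)$ alone determines an element of $I$. Hence disjoint intervals have distinct longest common prefixes.

Suppose that $I_1<\dots<I_t$ and $J_1<\dots<J_t$ form a $t$-grid in $M$. Let $U$ be the set of all prefixes of the nodes $\lcp(I_i)$, and let $V$ be the set of all prefixes of the nodes $\lcp(J_j)$. Both are trees with at least $t$ nodes. Take $(\xi,\eta)\in U\times V$. There are $i$ and $j$ such that $\xi$ is a prefix of every string in $I_i$ and $\eta$ is a prefix of every string in $J_j$. Since $M$ meets $I_i\times J_j$, the pair $(\xi,\eta)$ is unmarked. By repeatedly deleting leaves, we reduce $U$ and $V$ to trees with exactly $t$ nodes, and for these the bad event occurs. This proves the claim.

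The number of trees with $t$ nodes is at most the $t$th Catalan number, and so at most $4^t$. Fewer than $2^{\lambda+1}<64r\le t/2$ nodes have length at most $\lambda$. Therefore at least $t^2/2$ pairs of $U\times V$ may be marked, and
\[
\sum_{U,V}\Pr[A(U,V)]\le16^t\,e^{-qt^2/2}=(16e^{-4})^t<\tfrac12 .
\]

\medskip\noindent\emph{Events for (M2).}
For $x_1,\dots,x_4$ and $a=a_1\cdots a_r$, let $B(x_1,\dots,x_4,a)$ be the event that the string $y$ required by (M2) does not exist. Fix these arguments. Call a node $\eta$ \emph{blocked} if $(\xi,\eta)$ is marked for some prefix $\xi$ of some $x_i$. There are at most $4(\ell+1)\le28r$ such prefixes, so every node is blocked with probability at most $28rq<1/8$. Different nodes are blocked independently, because they depend on disjoint sets of pairs. We need a string of value $a$ with no blocked prefix.

Consider a node $\eta=w\,b_1a_1\cdots b_ja_j$, where $0\le j\le r$. Call it \emph{dead} if every string $y$ of value $a$ that extends $\eta$ has a blocked prefix longer than $\eta$. This event depends only on the proper extensions of $\eta$. We show by downward induction on $j$ that it has probability at most $1/4$. For $j=r$ the node is never dead. For $j<r$, the node $\eta$ is dead if and only if, for both $b\in\{0,1\}$,
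\begin{equation}\label{eq:dead}
\text{$\eta b$ is blocked,\quad or $\eta ba_{j+1}$ is blocked,\quad or $\eta ba_{j+1}$ is dead.}
\end{equation}
For each $b$, this has probability at most $1/8+1/8+1/4=1/2$. The events for $b=0$ and $b=1$ are independent, which completes the induction.

No node of length at most $\lambda$ is blocked. Thus $B(x_1,\dots,x_4,a)$ occurs if and only if all $2^\lambda\ge16r$ nodes of length $\lambda$ are dead. These events are independent, so
\[
\sum_{x_1,\dots,x_4,a}\Pr[B(x_1,\dots,x_4,a)]\le2^{4\ell+r}\cdot4^{-16r}\le2^{-7r}<\tfrac12 .
\]

\medskip\noindent\emph{Derandomization.}
The probabilities of all bad events sum to less than $1$, and we apply the method of conditional expectations. There are fewer than $4^{\ell+1}$ pairs to decide. There are $2^{O(r)}$ bad events, and they can be listed in time $2^{O(r)}$. After some pairs have been decided, the remaining marks are still independent. The conditional probability of $A(U,V)$ is then a product over $U\times V$. That of $B(x_1,\dots,x_4,a)$ is computed bottom-up from~\eqref{eq:dead}, in which the three events are independent. All these numbers are integer multiples of $q^{4^{\ell+1}}$, so they have $2^{O(r)}$ bits.

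We decide the pairs one at a time, always so that the sum of the conditional probabilities does not increase. At the end, every term is $0$ or $1$ and the sum is less than $1$. Hence no bad event occurs. The total time is $2^{O(r)}$.
\end{proof}

\begin{remark}
We claim no novelty for (M1) alone. Dense matrices with grids of only logarithmic order correspond to the lower bound $2^{\Omega(\sqrt k)}$ on F\"uredi--Hajnal limits, which is credited to Fox in~\cite{CK}. What the reduction needs in addition is (M2). The order of $t$ is best possible: by (M2) we have $|M|\ge2^r\cdot2^\ell$, whereas a $t$-grid-free relation on a domain of size $2^\ell$ has at most $2^{O(t)}\cdot2^\ell$ elements~\cite{Fox}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:thin}}

By adding values that appear in no relation, we may assume that the domain of $\cI$ is $\{0,1\}^r$. Compute $M$ by Lemma~\ref{lem:M}. The new instance $\cI'$ has the same constraint graph, the domain $\{0,1\}^\ell$, and the relations
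\[
R'_{uv}=\{(x,y)\in M\mid(\val(x),\val(y))\in R_{uv}\}.
\]
They are subsets of $M$, so they are $t$-grid-free. If $\alpha'$ is a solution of $\cI'$, then $\val\circ\,\alpha'$ is a solution of $\cI$.

Conversely, let $\alpha$ be a solution of $\cI$. We choose $\alpha'(1),\dots,\alpha'(p)$ in this order. When we reach $v$, there are at most four variables $u$ with $(u,v)\in F$, and all of them have been assigned, since $u<v$. By (M2), there is a string $\alpha'(v)$ of value $\alpha(v)$ such that $(\alpha'(u),\alpha'(v))\in M$ for all these $u$. The resulting map is a solution of $\cI'$. \qed

\section{Encoding Constraints by Permutations}\label{sec:encode}

We now prove Theorem~\ref{thm:reduction}. Throughout this section, $\cI$ is a binary CSP instance of maximum degree at most $4$, with $p$ variables, $m\le2p$ constraints and domain $[N]$, whose relations are all $t$-grid-free. Section~\ref{sec:layout} gives an encoding that is correct provided that one distinguished point is mapped to its counterpart. Section~\ref{sec:small} bounds the grids in the text, and Section~\ref{sec:anchor} uses this bound to fix the distinguished point.

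\subsection{Projections and Flips}\label{sec:layout}

We describe each point by an $x$-key and a $y$-key in $\mathbb Z^4$. The horizontal and vertical orders are the lexicographic orders of these keys. The permutation $\tau_0$ consists of the following points.

\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Point} & \textbf{$x$-key} & \textbf{$y$-key} & \textbf{Range}\\
\midrule
$z$ & $(0,0,0,0)$ & $(0,0,0,0)$ & \\
$\colm(v)$ & $(v,0,0,0)$ & $(-v,0,0,0)$ & $v\in[p+1]$\\
$\rowm(v)$ & $(-v,0,0,0)$ & $(v,0,0,0)$ & $v\in[p+1]$\\
$\opn(v,a)$ & $(v,a,0,0)$ & $(v,a,p+1,0)$ & $v\in[p]$, $a\in[N]$\\
$\cls(v,a)$ & $(v,a,p+1,0)$ & $(v,a,0,0)$ & $v\in[p]$, $a\in[N]$\\
$\pair(u,v,a,b)$ & $(u,a,v,b)$ & $(v,b,u,a)$ & $(u,v)\in F$, $(a,b)\in R_{uv}$\\
\bottomrule
\end{tabular}
\end{center}

All $x$-keys are distinct, and so are all $y$-keys. The permutation $\pi_0$ is obtained by the same construction from the instance with the same constraint graph, the domain $\{1\}$, and all relations equal to $\{(1,1)\}$. Thus $|\pi_0|=4p+m+3$.

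For $u,v\in[p]$, the \emph{cell} $(u,v)$ of either permutation is the set of points that lie horizontally between $\colm(u)$ and $\colm(u+1)$, and vertically between $\rowm(v)$ and $\rowm(v+1)$. The cell $(v,v)$ consists of the points $\opn(v,a)$ and $\cls(v,a)$. For $(u,v)\in F$, the cell $(u,v)$ consists of the points $\pair(u,v,a,b)$. All other cells are empty.

In the terminology of~\cite{JLVW}, the points $\pair(u,v,a,b)$ form a part of the flip: they are ordered horizontally by $(a,b)$ and vertically by $(b,a)$. The points $\opn$ and $\cls$ act as brackets that impose the projection constraints.

\begin{lemma}\label{lem:layout}
The instance $\cI$ is satisfiable if and only if there is an occurrence of $\pi_0$ in $\tau_0$ that maps $z$ to $z$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a solution. Map $z$ and the points $\colm(v)$ and $\rowm(v)$ to their namesakes, and map
\begin{gather*}
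\opn(v,1)\mapsto\opn(v,\alpha(v)),\qquad \cls(v,1)\mapsto\cls(v,\alpha(v)),\\
\pair(u,v,1,1)\mapsto\pair(u,v,\alpha(u),\alpha(v)).
\end{gather*}
The images exist because $\alpha$ is a solution. The map does not change the first or the third entry of any key. Consider two keys of $\pi_0$ for the same axis. If their first entries differ, then their order is preserved. Otherwise, they have a common first entry $v\in[p]$. If one of them is $(v,0,0,0)$, then it is the smaller one both before and after the mapping. If not, their second entries are both $1$ before the mapping and both $\alpha(v)$ after it, and their third entries differ. So the order is preserved in every case.

Conversely, let $f$ be an occurrence with $f(z)=z$. In both permutations, the points below $z$ are exactly $\colm(1),\dots,\colm(p+1)$. Since $f$ is injective and preserves the orders, it maps each of them to its namesake. The same holds for the points $\rowm(v)$, which are exactly the points to the left of $z$. Hence $f$ maps every cell of $\pi_0$ into the corresponding cell of $\tau_0$.

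In the cell $(v,v)$ of $\tau_0$, a point with a smaller value $a$ lies to the left of and below every point with a larger value. So the only decreasing pairs in this cell are the pairs $\opn(v,a),\cls(v,a)$. As $\opn(v,1),\cls(v,1)$ is a decreasing pair of $\pi_0$, there is a value $\alpha(v)$ such that $f$ maps it to $\opn(v,\alpha(v)),\cls(v,\alpha(v))$.

Now let $(u,v)\in F$. We have $f(\pair(u,v,1,1))=\pair(u,v,a,b)$ for some $(a,b)\in R_{uv}$. The point $\pair(u,v,1,1)$ lies horizontally between $\opn(u,1)$ and $\cls(u,1)$. Therefore
\[
(u,\alpha(u),0,0)<(u,a,v,b)<(u,\alpha(u),p+1,0),
\]
which gives $a=\alpha(u)$. It also lies vertically between $\cls(v,1)$ and $\opn(v,1)$, which gives $b=\alpha(v)$ in the same way. Thus $\alpha$ is a solution.
\end{proof}

The condition on $z$ cannot simply be dropped.

\begin{example}
Suppose, contrary to our standing assumption, that some relation is $R_{uv}=[N]^2$ with $N\ge|\pi_0|$. Then the cell $(u,v)$ is the whole flip and has an $N$-grid. This cell alone contains $\pi_0$, regardless of the other constraints.
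\end{example}

\subsection{The Text Has Only Small Grids}\label{sec:small}

We first consider a single cell.

\begin{lemma}\label{lem:cell}
Every cell of $\tau_0$ is $3t$-grid-free.
\end{lemma}

\begin{proof}
A $3$-grid contains three points that are pairwise decreasing, and a cell $(v,v)$ has no such points. So consider a cell $(u,v)$ with $(u,v)\in F$. We identify its points with the pairs $(a,b)\in R_{uv}$. Among points with the same $a$, both orders agree with the order of $b$, so no two of them form a decreasing pair. The same holds for points with the same $b$.

Suppose that $I_1<\dots<I_{3t}$ and $J_1<\dots<J_{3t}$ form a grid in the cell. Let $A_i$ be the set of first components of the points of the cell whose $x$-coordinate lies in $I_i$. Then $\max A_i\le\min A_{i+1}$. If $\max A_i=\min A_{i+3}=a$, then $A_{i+1}=A_{i+2}=\{a\}$. In that case, a point in $I_{i+1}\times J_2$ and a point in $I_{i+2}\times J_1$ form a decreasing pair with the same first component, which is impossible. Hence $A_1<A_4<\dots<A_{3t-2}$.

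Symmetrically, the sets $B_j$ of second components of the points with $y$-coordinate in $J_j$ satisfy $B_1<B_4<\dots<B_{3t-2}$. The intervals spanned by these two sequences of sets form a $t$-grid in $R_{uv}$, a contradiction.
\end{proof}

The next lemma combines the cells. It matters for our bound that the number of cells and the order of the grids inside them contribute additively. A \emph{box} is a closed axis-parallel rectangle, possibly a single point.

\begin{lemma}\label{lem:boxes}
Let $S$ be a permutation that is covered by $c$ boxes. Suppose that every horizontal line and every vertical line meets at most $\Delta$ of the boxes, and that $S\cap Q$ is $h$-grid-free for each box $Q$. If $S$ has a $g$-grid, then $g\le\sqrt c+2\Delta(h+1)$.
\end{lemma}

\begin{proof}
A $g$-grid gives $g-1$ vertical and $g-1$ horizontal lines that divide the plane into $g^2$ open zones, each containing a point of $S$. Suppose that a box $Q$ meets $i_Q$ of the vertical lines and $j_Q$ of the horizontal lines. If $i_Q,j_Q\ge h+1$, then $Q$ contains an $h\times h$ array of zones, and these give an $h$-grid in $S\cap Q$. Hence $\min(i_Q,j_Q)\le h$, and the number of zones that meet $Q$ is at most
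\[
(i_Q+1)(j_Q+1)\le1+(h+1)(i_Q+j_Q).
\]
Every zone meets some box, and $\sum_Q(i_Q+j_Q)\le2\Delta g$. It follows that $g^2\le c+2\Delta(h+1)g$. If $g>\sqrt c+2\Delta(h+1)$, then multiplying by $g$ contradicts this inequality.
\end{proof}

\begin{corollary}\label{cor:free}
The permutation $\tau_0$ is $g$-grid-free for $g=\lceil\sqrt{3p+m+3}\,\rceil+30t+11$.
\end{corollary}

\begin{proof}
Cover $\tau_0$ by the bounding boxes of its at most $p+m$ non-empty cells, together with one box for each of the $2p+3$ points $z$, $\colm(v)$ and $\rowm(v)$. The bounding box of a cell contains no point from outside that cell. A vertical line meets either one of the single-point boxes and nothing else, or only boxes of cells $(u,\cdot)$ for one variable $u$. At most five such cells are non-empty, since the maximum degree is at most $4$. The same holds for horizontal lines. Now apply Lemma~\ref{lem:boxes} with $\Delta=5$ and $h=3t$, using Lemma~\ref{lem:cell}.
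\end{proof}

\subsection{The Anchor}\label{sec:anchor}

Let $g$ be as in Corollary~\ref{cor:free}, and define the permutation
\[
\gamma=\{P_{ij}\mid0\le i,j<g\},\qquad P_{ij}=(gi+j,\ gj+g-1-i).
\]
Its coordinates take every value in $\{0,\dots,g^2-1\}$ once on each axis. We call $\{P_{ij}\mid0\le j<g\}$ its \emph{$i$th column}.

\begin{lemma}\label{lem:simple}
The permutation $\gamma$ has a $g$-grid and is simple.
\end{lemma}

\begin{proof}
The intervals $[gi,gi+g-1]$ with $0\le i<g$, taken on both axes, form a $g$-grid.

Let $K$ be a block with at least two points. It contains two horizontally consecutive points. These are either $P_{ij}$ and $P_{i,j+1}$, or $P_{i,g-1}$ and $P_{i+1,0}$, and in both cases their $y$-coordinates differ by at least $g$. So the $y$-coordinates of $K$ cover all residues modulo $g$, which means that $K$ meets every column. In particular it meets columns $0$ and $g-1$. Since $g\ge3$, it contains all of column $1$.

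The points $P_{1,0}$ and $P_{1,g-1}$ have $y$-coordinates $g-2$ and $g^2-2$, so $K$ contains every point whose $y$-coordinate lies between these two numbers. This includes the leftmost point $P_{0,0}=(0,g-1)$ and the rightmost point $P_{g-1,g-1}=(g^2-1,g^2-g)$. Hence $K=\gamma$.
\end{proof}

Let $\pi$ and $\tau$ be obtained from $\pi_0$ and $\tau_0$ by inflating $z$ by $\gamma$. We denote the two resulting blocks by $\gamma_\pi$ and $\gamma_\tau$.

\begin{lemma}\label{lem:anchor}
The pattern $\pi$ occurs in $\tau$ if and only if $\cI$ is satisfiable.
\end{lemma}

\begin{proof}
If $\cI$ is satisfiable, take the occurrence of $\pi_0$ in $\tau_0$ from Lemma~\ref{lem:layout}, and map $\gamma_\pi$ identically onto $\gamma_\tau$.

Conversely, let $f$ be an occurrence of $\pi$ in $\tau$, and let $K=\{P\in\gamma_\pi\mid f(P)\in\gamma_\tau\}$. As $\gamma_\tau$ is a block of $\tau$ and $f$ preserves both orders, $K$ is a block of $\gamma_\pi$. By Lemma~\ref{lem:simple}, either $|K|\le1$ or $K=\gamma_\pi$.

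If $|K|\le1$, then we restrict $f$ to $\gamma_\pi$ and contract $\gamma_\tau$ back to $z$. This gives an occurrence of $\gamma$ in $\tau_0$. It is impossible, because $\gamma$ has a $g$-grid and $\tau_0$ has none. So $f$ maps $\gamma_\pi$ into $\gamma_\tau$. The two blocks have the same size, so $f$ maps $\gamma_\pi$ onto $\gamma_\tau$, and it maps no other point there. Contracting both blocks gives an occurrence of $\pi_0$ in $\tau_0$ that maps $z$ to $z$. By Lemma~\ref{lem:layout}, $\cI$ is satisfiable.
\end{proof}

We can now assemble the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Apply Theorem~\ref{thm:thin}, so that $t=2048r$ and $N\le2^{6r}$, and construct $\pi$ and $\tau$ as above. This takes time polynomial in $p$ and $2^r$, and it is correct by Lemma~\ref{lem:anchor}. Since $m\le2p$, we have $g=\Theta(\sqrt p+r)$. Thus
\[
|\pi|=4p+m+2+g^2=\Theta(p+r^2),\qquad |\tau|\le g^2+2(p+1)+2pN+mN^2\le p\cdot2^{O(r)}.
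\]
To bound the grids in $\tau$, repeat the proof of Corollary~\ref{cor:free} with the bounding box of $\gamma_\tau$ in place of $z$. This box contains only $g^2$ points, so Lemma~\ref{lem:boxes} applies with $h=g+1\ge3t$. It shows that $\tau$ is $O(g)$-grid-free.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

It remains to supply hard CSP instances with $p=\Theta(r^2)$. The lower bound of Marx~\cite{Marx} for sparse CSPs is usually stated with an arbitrary factor $f(p)$, and in that form it says nothing about a prescribed relation between $p$ and the domain size. We therefore give the reduction explicitly. The method is known: embedding by routing is due to Marx, and simpler versions were given by Karthik et al.~\cite{KMPS} and, with Bene\v{s} networks, by Curticapean et al.~\cite{CDNW}.

\subsection{From Colouring to Sparse CSPs}

\begin{lemma}\label{lem:route}
Let $G$ be a graph with $\nu$ vertices and maximum degree at most $4$. Let $d\ge1$ and $s=\lceil\nu/2^d\rceil$, where $2^d\le\nu$. In time $2^{O(s)}\nu^{O(1)}$ one can compute a binary CSP instance of maximum degree at most $4$, with $(2d+1)2^d$ variables and domain size at most $2^{8s}$, that is satisfiable if and only if $G$ is $3$-colourable.
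\end{lemma}

\begin{proof}
Partition $V(G)$ into sets $V_x$, $x\in\{0,1\}^d$, of size at most $s$, and orient the edges of $G$ arbitrarily. Form a bipartite multigraph on two copies of $\{0,1\}^d$, with one edge from $x$ to $y$ for every arc from $V_x$ to $V_y$. Its maximum degree is at most $4s$. By K\H{o}nig's edge-colouring theorem, its edges can be partitioned into $4s$ matchings in polynomial time. Extend each matching to a permutation of $\{0,1\}^d$, and apply Theorem~\ref{thm:benes}. This assigns to every arc from $V_x$ to $V_y$ a path from $(0,x)$ to $(2d,y)$ in $B_d$. Each vertex of $B_d$ lies on at most $4s$ of these paths.

Let $H$ be $B_d$ with an additional edge between $(0,x)$ and $(2d,x)$ for every $x$. Its maximum degree is at most $4$, and it has no isolated vertex. We give each vertex of $H$ a \emph{bag} of vertices of $G$. The set $V_x$ is put into the bags of $(0,x)$ and $(2d,x)$. The tail of each arc is put into all bags along the path of that arc. Then:
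\begin{enumerate}
\item every bag has at most $5s$ elements;
\item for $u\in V_x$, the vertices of $H$ whose bags contain $u$ induce a connected subgraph, since they are covered by the edge between $(0,x)$ and $(2d,x)$ and by paths that start at $(0,x)$; and
\item both ends of an arc from $V_x$ to $V_y$ lie in the bag of $(2d,y)$.
\end{enumerate}

The CSP has constraint graph $H$ and domain $[3]^{5s}$, which has size at most $2^{8s}$. A value of a variable is read as a colouring of its bag, with surplus coordinates ignored. The relation on an edge of $H$ requires that the two colourings are proper on the subgraphs of $G$ induced by the two bags, and that they agree on the intersection of the bags.

A proper $3$-colouring of $G$ gives a solution by restriction. Conversely, by (2) a solution gives each vertex of $G$ a single colour, and by (3) this colouring is proper.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

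Let $G$ be a graph with $\nu$ vertices and maximum degree at most $4$, where $\nu$ is sufficiently large. Choose $d$ such that $2^d=\Theta(\nu^{2/3}/\log^{1/3}\nu)$. Then
\[
s=\lceil\nu/2^d\rceil=\Theta\big((\nu\log\nu)^{1/3}\big),\qquad (2d+1)2^d=\Theta\big((\nu\log\nu)^{2/3}\big)=\Theta(s^2).
\]
Apply Lemma~\ref{lem:route}, and then Theorem~\ref{thm:reduction} with $p=(2d+1)2^d$ and $r=8s$. In time $2^{O(s)}$ we obtain an instance $(\pi,\tau)$ of \PPM{} that is a yes-instance if and only if $G$ is $3$-colourable. It satisfies
\[
k=|\pi|=\Theta(s^2)=\Theta\big((\nu\log\nu)^{2/3}\big),\qquad n=|\tau|\le2^{O(s)}=2^{O(\sqrt k)},
\]
and $\tau$ is $O(\sqrt k)$-grid-free. In particular, $k^{3/2}/\log k\le C\nu$ for an absolute constant $C$.

Let $\delta$ be as in Theorem~\ref{thm:col}, and put $c=\delta/(2C)$. An algorithm that solves these instances in time $2^{ck^{3/2}/\log k}n^{O(1)}$ decides whether $G$ is $3$-colourable in time $2^{\delta\nu/2+O(s)}$. Since $s=o(\nu)$, this is $O(2^{\delta\nu})$, which contradicts Theorem~\ref{thm:col}. \qed

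\subsection{Consequences}\label{sec:consequences}

We finish with the statements announced in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:ppm}
Assuming ETH, \PPM{} cannot be solved in time $n^{o(k/\log k)}$. Nor can it be solved in time $2^{o(kt/\log k)}n^{O(1)}$, where $t$ is the least integer such that the text is $t$-grid-free.
\end{corollary}

\begin{proof}
The instances in Theorem~\ref{thm:main} have $\log n=O(\sqrt k)$ and $t=O(\sqrt k)$. On these instances, both running times are $2^{o(k^{3/2}/\log k)}n^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:csp}
Deciding whether a binary CSP instance is satisfiable is W[1]-hard parameterized by the number of variables, even if the maximum degree is at most $4$ and all relations are $O(\log N)$-grid-free, where $[N]$ is the domain.
\end{corollary}

\begin{proof}
\textsc{Grid Tiling} is W[1]-hard~\cite{book}, and it is a binary CSP whose constraint graph is a square grid with side length equal to the parameter. Apply Theorem~\ref{thm:thin} with the least admissible $r$. This takes polynomial time and keeps the constraint graph. The new domain has size $N=2^\ell\ge2^{2r}$, and the relations are $2048r$-grid-free.
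\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that, under ETH, the dependence on the pattern length in any FPT algorithm for \PPM{} is at least $2^{k^{3/2-o(1)}}$. In particular, running time $2^{O(k\log k)}n^{O(1)}$ is impossible. The proof separates projections from flips, as in~\cite{JLVW}, and then shows that the flips can be thinned until their grids have logarithmic order without changing satisfiability. Several questions remain.

\paragraph{The exponent between $3/2$ and $2$.}
We do not know whether $2^{O(k^2)}n$ is optimal. On $O(\sqrt k)$-grid-free texts the Guillemot--Marx algorithm runs in time $2^{O(k^{3/2})}n$, so a lower bound with a larger exponent must use texts with larger grids. Our anchor is a grid itself, and it spends $g^2$ points to exclude grids of order $g$. A cheaper anchor of the same kind would be a permutation of length $k$ that is avoided by $N\times N$ matrices with $2^{\omega(\sqrt k)}N$ ones. We know of no such permutations. Their existence is part of the problem of determining the largest F\"uredi--Hajnal limits~\cite{Fox,CK}.

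\paragraph{The logarithmic factor.}
The factor $\log k$ enters only through Lemma~\ref{lem:route}. If binary CSPs of maximum degree $4$ with $p=\Theta(r^2)$ variables and domain size $2^r$ require time $2^{\Omega(pr)}$, then Theorem~\ref{thm:reduction} gives the bound $2^{\Omega(k^{3/2})}$. This would be tight for $O(\sqrt k)$-grid-free texts. Whether sparse CSPs admit such a lower bound is a version of the question raised in~\cite{Marx}.

\paragraph{Other win/win algorithms.}
Theorem~\ref{thm:thin} is not specific to permutations. Other FPT algorithms, such as the one in~\cite{Hatzel}, also exclude a large grid and then run a dynamic program whose width comes from the Marcus--Tardos theorem. It would be interesting to know for which of these problems grid-free constraints can be encoded cheaply enough to exclude running time $2^{O(k\log k)}n^{O(1)}$.

\end{document}
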